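\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Tr}{\operatorname{Tr}}
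\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}
\title[Integral $p$-adic Hecke $L$-functions]{Integral $p$-adic $L$-functions of Hecke characters at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $2d$ containing a CM field, and let $p$ be any prime.
We construct an integral alternating $d$-form on the Iwasawa cohomology of $K\otimes\Q_p$
whose values on Bloch-Kato exponentials are the critical values of the Hecke $L$-functions of $K$.
A single form interpolates all critical infinity types, all CM types and all $p$-power conductors.
This extends Katz's interpolation theorem, in all of its variables, to non-ordinary and ramified primes.
We deduce congruences between Hecke $L$-values, bounded signed anticyclotomic $p$-adic $L$-functions
of CM fields, and cyclotomic $p$-adic $L$-functions of the kind predicted by Perrin-Riou.
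\end{abstract}

\maketitle

\section{Introduction}

Katz \cite{Ka1} interpolated the critical Hecke $L$-values of a CM field by a $p$-adic measure,
assuming that the CM type is ordinary at $p$. Kings and Sprang \cite{KS1} extended this to all
totally imaginary fields under the same assumption. Much less is known at non-ordinary primes.
For an imaginary quadratic field, $p$-adic Fourier theory gives a distribution in one variable
(Boxall \cite{Bo}, Schneider-Teitelbaum \cite{ST}), which need not be bounded.
Bannai and Kobayashi \cite{BK2} estimated its denominators and recovered the congruences
of Katz \cite{Ka2} and Chellali \cite{Ch}. See also \cite{AI} and \cite{GHH}.
In higher degree, the closest result is the recent theorem of Kings and Sprang \cite{KS2}.
For unramified $p$, they construct a rigid analytic function on a subvariety of the space of characters.
It interpolates the characters whose infinity type is supported on one fixed CM type,
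and they leave open the families in which the conjugate weights also vary.

For an imaginary quadratic field there is a bounded object which sees all weights.
The elliptic units define, by local duality, a linear form on local Iwasawa cohomology,
and Kato's reciprocity law \cite{Kato} expresses its values on Bloch-Kato exponentials as $L$-values.
In degree $2d$ one expects an alternating $d$-form. It should come from Rubin-Stark elements,
whose existence and reciprocity laws are both conjectural (see \cite{Bu}, \cite{BL}).
In this article we construct such a form unconditionally.

To state the result, fix embeddings of $\overline\Q$ in $\C$ and in $C=\C_p$.
Let $k$ be the residue field of $C$ and $W=W(k)$. Let $K$ be a number field of degree $2d$
containing a CM field, and let $I$ be the set of its embeddings.
A CM type $\Sigma\subset I$ is always one lifted from a CM subfield.
Let $\ff$ be an ideal prime to $p$ such that no root of unity other than $1$ is congruent to $1$ modulo $\ff$,
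and let $\fc$ be an ideal prime to $p\ff$.
Put $\cG=\mathrm{Gal}(K(\ff p^\infty)/K)$ and $\Lambda=\Z_p[[\cG]]$.
The Artin map sends uniformizers to geometric Frobenius elements, and we use it to regard
characters of Galois groups as characters of ideles. For a continuous character $\eta:\cG\to R^\times$, put
$$H^1(K_p,\eta)=\bigoplus_{v\mid p}H^1(K_v,R(\eta)).$$

Let $\chi$ be an algebraic Hecke character of conductor dividing $\ff p^\infty$ and infinity type
$n\in\Z^I$. Thus $\chi((\lambda))=\lambda^n=\prod_\tau\tau(\lambda)^{n_\tau}$ for $\lambda$ congruent to $1$
modulo the conductor. It is \emph{critical of type $\Sigma$} if $\{\tau: n_\tau<0\}$ is the CM type $\Sigma$.
We regard $\chi$ as a character of $\cG$ with values in the ring of integers $O$ of a finite extension of $\Q_p$.
The tangent space $\bigoplus_{v\mid p} D_{\dR}(K_v,\chi)/\mathrm{Fil}^0$ then has, after extension of scalars, a basis
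$(e_{\chi,\sigma})_{\sigma\in\Sigma}$ whose periods are monomials in Lubin-Tate periods.
This basis is purely local, and is defined in \eqref{eq:e}. We write $\exp$ for the Bloch-Kato exponential,
and $L_{p\ff}(\chi,s)$ for the $L$-function without its Euler factors at $p\ff$.

\begin{theorem}\label{thm:main}
For every finite flat commutative $\Z_p$-algebra $R$ and continuous character $\eta:\cG\to R^\times$,
there is an $R$-linear map
$$\cL_\eta:\ \textstyle\bigwedge^d_R H^1(K_p,\eta)\longrightarrow W\otimes_{\Z_p}R$$
with the following properties.

i) The maps $\cL_\eta$ are compatible with ring homomorphisms $R\to R'$. In the limit they give
a $\Lambda$-linear map $\cL:\bigwedge^d_\Lambda H^1(K_p,\Lambda)\to W[[\cG]]$.

ii) For each CM type $\Sigma$ there are periods $\Omega\in(\C^\times)^I$ and $\Omega_p\in (C^\times)^I$,
an element $g_\Sigma\in\cG$ and a sign, such that for every critical $\chi$ of type $\Sigma$ we have
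$$\cL_\chi\Bigl(\bigwedge_{\sigma\in\Sigma}\exp e_{\chi,\sigma}\Bigr)=L^*(\chi):=
\pm\frac{\chi(g_\Sigma)}{\Omega_p^{\,n}}\cdot\Omega^{n}\bigl(N\fc-\chi(\fc)^{-1}\bigr)L_{p\ff}(\chi,0).$$
The number after the dot is algebraic, and $\cL_\chi$ is extended $C$-linearly.
\end{theorem}

The periods are the complex and crystalline periods of $\C^\Sigma/\cO_K$.
There is no hypothesis on $p$. At an ordinary prime, the part of the exterior power relevant to $\Sigma$
has rank one, so that it carries essentially one measure, as in Katz's theorem.
In general, the failure of boundedness is confined to the local vectors $\exp e_{\chi,\sigma}$.
One consequence is the following form of the Kummer congruences.

\begin{corollary}\label{cor:cong}
Let $\chi$ be critical, and let $c_1,\dots,c_d\in H^1(K_p,\chi)$ be integral classes such that
$c_i=\exp(\sum_\sigma\lambda_{i\sigma}e_{\chi,\sigma})$ after extension of scalars. Then
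$$\det(\lambda_{i\sigma})\,L^*(\chi)\in\cO_C.$$
Let $\chi'$, $c_i'$, $\lambda'_{i\sigma}$ be a second such system, possibly of another CM type.
If $\chi\equiv\chi'$ and $c_i\equiv c_i'$ modulo an ideal $\mathfrak n$ of $O$, then
$$\det(\lambda_{i\sigma})\,L^*(\chi)\equiv\det(\lambda'_{i\sigma})\,L^*(\chi')\mod \mathfrak n\cO_C.$$
\end{corollary}

Evaluating $\cL$ on suitable local classes gives $p$-adic $L$-functions in the usual sense.
Theorem \ref{thm:signed} extends Rubin's bounded anticyclotomic $p$-adic $L$-function \cite{Ru} to CM fields
of any degree, when $p$ is odd and splits completely in the totally real subfield.
Theorem \ref{thm:cyc} gives cyclotomic $p$-adic $L$-functions for the Hecke characters of CM abelian varieties
over any $K$, at all odd unramified primes of good reduction.
We do not construct global cohomology classes, and we do not prove that the interpolation formula
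determines $\cL$ in general.

The proof is as follows. Classes $c_1,\dots,c_d$ in local Galois cohomology give a class of degree $d$ on a space $Q$ of
divisors on Fargues-Fontaine curves. A covering of $Q$ is an open subset of the perfectoid cover of
a CM abelian variety. The structure sheaf of that cover has no higher cohomology, and this turns the class into a number.
If the $c_i$ are exponentials, the class is supported at one point of $Q$, and the number can be computed over $\C$.

The geometry of divisors is due to Fargues \cite{Fa}. Li-Huerta \cite{LH} used it for the local plectic conjecture.
The idea of working on a single CM abelian variety is due to Bannai-Kobayashi \cite{BK1}.
The functional of \S\ref{sec:EK} is a dual form of the equivariant class of Kings-Sprang \cite{KS1},
and its computation uses Gaussian forms in the manner of Levin \cite{Le} and Bergeron-Charollois-Garc\'ia \cite{BCG}.

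\section{Divisors on the Fargues-Fontaine curve}

We use the language of v-sheaves \cite{Sc}. Let $E\subset C$ be a finite extension of $\Q_p$, with uniformizer $\pi$,
residue field of order $q=p^f$ and maximal unramified subfield $E_0$.
For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $k$ with pseudo-uniformizer $\varpi$, let $B(S)$ be the ring of functions on
$\cY_S=\Spa W(R^+)\setminus\{p[\varpi]=0\}$, with its Frobenius $\varphi$. For $r\ge0$, put
$$\B_r(S)=(B(S)\otimes_{E_0}E)^{\varphi^f=\pi^r},\qquad \B_r^*=\B_r\setminus\{0\},\qquad \Div^r=\B_r^*/E^\times.$$
Thus $\B_0=E$ and $\Div^0$ is a point. We recall the following.

\begin{theorem}[{\cite[\S2]{Fa}, \cite[\S\S II.1--II.3]{FS}}]\label{thm:div}
i) The sheaf $\B_1$ is the universal cover of the Lubin-Tate group. We have
$\B_1^*=\Spa k(\!(T^{1/p^\infty})\!)$, with $\pi$ acting by $T\mapsto T^q$, and
$\Div^1=(\Spa\breve E)^\diamond/\varphi^{f\Z}$.

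ii) The sheaf $\Div^r$ is proper over $k$. Multiplication $(\Div^1)^r\to\Div^r$ is a quasi-pro-\'etale cover,
and identifies $\Div^r$ with the sheaf quotient by $\fS_r$.
\end{theorem}

Put $\mathbf F=C^\flat$, and let $t\in\B_1(\mathbf F)$ generate the Tate module of the Lubin-Tate group.
If an element $w$ of the Weil group of $E$ acts on $k$ by $\varphi^{fm}$, then $w'=w\varphi^{-fm}$
is a $k$-linear automorphism of $\mathbf F$. For this action, $t:\Spa\mathbf F\to\Div^1$ is a torsor under the Weil group.
Lubin-Tate theory and the relation $\varphi^f t=\pi t$ give
\begin{equation}\label{eq:art}
w'(t)=\mathrm{Art}^{-1}(w)\,t.
\end{equation}
Let $\eta:G_E\to R^\times$ be a character, with $R$ finite flat over $\Z_p$. The $R$-valued functions $h$ on $\B_1^*$ such that
\begin{equation}\label{eq:hom}
h(ux)=\eta(u)^{-1}h(x)\qquad(u\in E^\times)
\end{equation}
form a local system on $\Div^1$. By \eqref{eq:art} it is the local system attached to the representation $\eta$.
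So a class in $H^1(E,\eta)$ defines a class in its first cohomology.

From now on we base change all these spaces to $C$, where they carry the sheaves $\cO^+\subset\cO$.
Let $\cO(\eta)$ be the sheaf on $\Div^r$ of $\cO\otimes R$-valued functions on $\B_r^*$ satisfying \eqref{eq:hom},
and define $\cO^+(\eta)$ in the same way. We have obtained a map
\begin{equation}\label{eq:gal}
H^1(E,\eta)\to H^1(\Div^1,\cO^+(\eta)).
\end{equation}
For a character $\chi$ with values in $O\subset C$, we take $\cO(\chi)$ to consist of $\cO$-valued functions.

For an embedding $\tau:E\to C$, write $\tau|_{E_0}=\varphi^{j(\tau)}$ with $0\le j(\tau)<f$.
Fix $\tilde\tau\in G_{\Q_p}$ which extends $\tau$ and induces $\varphi^{j(\tau)}$ on $W$. Fontaine's map $\theta$ gives functions
$\ell_\tau=\theta\varphi^{j(\tau)}\otimes\tau$ on $\B_r$, and
$$\ell_\tau(ux)=\tau(u)\ell_\tau(x),\qquad \ell_\tau(xx')=\ell_\tau(x)\ell_\tau(x').$$
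The function $\ell_\tau$ is evaluation at a point $\infty_\tau$ of the curve, and these points are distinct.
We also regard $\infty_\tau$ as a $C$-point of $\Div^1$. It is the divisor of
$\xi_\tau=\tilde\tau\varphi^{-j(\tau)}(t)\in\B_1^*(C)$. The Lubin-Tate periods
$$t_{\sigma,\tau}=(\varphi^{j(\tau)-j(\sigma)}\otimes\tilde\sigma^{-1}\tau)(t)\in B_{\dR}^+$$
are units for $\tau\neq\sigma$, while $t_{\sigma,\sigma}=t$ is a uniformizer.

Now let $\chi:G_E\to O^\times$ satisfy
\begin{equation}\label{eq:eps}
\chi(u)^{-1}=\epsilon(u)\,u^n\qquad(u\in E^\times),
\end{equation}
with $\epsilon$ locally constant. Let $\mathbf L$ be the algebraic closure of $W[1/p]$ in $C$,
which lifts uniquely to $B^+_{\dR}$. The space $D_{\dR}(\chi)\otimes_O\mathbf L\subset B_{\dR}\otimes_{\Q_p}\mathbf L$
is the sum of lines $D_\tau$ on which $E$ acts through $\tau$.
The map $\iota_\sigma(b\otimes l)=b\,\tilde\sigma^{-1}(l)$ kills $D_\tau$ for $\tau\ne\sigma$ and is injective on $D_\sigma$.
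A small open subgroup of inertia acts by the same character on a nonzero element of $\iota_\sigma(D_\sigma)$ and on
$\prod_\tau t_{\sigma,\tau}^{n_\tau}$, so their ratio lies in $\mathbf L$.
Hence there is a unique $e_{\chi,\sigma}\in D_\sigma$ with
\begin{equation}\label{eq:e}
\iota_\sigma(e_{\chi,\sigma})=\prod_\tau t_{\sigma,\tau}^{\,n_\tau}.
\end{equation}
The $e_{\chi,\sigma}$ with $n_\sigma<0$ form a basis of the tangent space.

For $r\le[E:\Q_p]$, the space $\B_r$ is perfectoid, being the universal cover of a $p$-divisible group.
We write $[X]$ for the maximal Hausdorff quotient of $|X|$. It is locally compact for all spaces to which we apply it.

\begin{lemma}\label{lem:rho}
For $r\le[E:\Q_p]$ there is a proper continuous map $\rho:[\B_r^*]\to\R$ with $\rho(ux)=\rho(x)+\mathrm{ord}(u)$.
\end{lemma}
\begin{proof}
For $r=0$ take $\mathrm{ord}$, and for $r=1$ take $\log_q(-\log|T|)$. In general put $\rho(x_1\cdots x_r)=\sum\rho(x_i)$.
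This is well defined by Theorem \ref{thm:div}. It is continuous because a surjection of v-sheaves induces a quotient map.
The set $\{|\rho|\le c\}$ lies in the image of the compact set on which $0\le\rho(x_i)\le1$ for $i<r$ and $|\rho(x_r)|\le c+r$.
\end{proof}

Thus $E^\times$ acts properly on $[\B_r^*]$, and it acts freely on $C$-points. So for $\xi\in\B_r^*(C)$ there is a locally constant
function $\epsilon_\xi$ near $E^\times\xi$ with $\epsilon_\xi(\xi)=1$ and $\epsilon_\xi(ux)=\epsilon(u)\epsilon_\xi(x)$.
Its germ along the orbit is unique.

We use the usual notation for local cohomology classes. If $h_1,\dots,h_r$ are sections of line bundles with common zero
locus $Z$, and $h$ is a section of a module near $Z$, then $[h/h_1\cdots h_r]\in H^r_Z$ is the cup product of $h$
with the boundaries of the sections $1/h_i$. This construction commutes with pullback, and makes sense equivariantly.
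By \eqref{eq:eps}, $\epsilon_\xi\ell^n=\epsilon_\xi\prod\ell_\tau^{n_\tau}$ is a meromorphic section of $\cO(\chi)$.

\begin{proposition}\label{prop:exp}
Suppose that $n_\sigma<0$. Up to a universal sign, the image of $\exp e_{\chi,\sigma}$ in $H^1(\Div^1,\cO(\chi))$
is the class $[\epsilon_{\xi_\sigma}\ell^n]$ supported at $\infty_\sigma$.
\end{proposition}
\begin{proof}
Let $L\subset\mathbf L$ be a sufficiently large finite extension of $W[1/p]$. Choose
$\beta\in B_{\mathrm{cris}}^{\varphi=1}\otimes L$ with $\beta-e_{\chi,\sigma}\in B_{\dR}^+\otimes L$.
By definition, $\exp e_{\chi,\sigma}$ is the class of the cocycle $c(g)=\chi(g)g(\beta)-\beta$.

The Weil group torsor over $\Div^1$ is $\cY_{\mathbf F}\times_{W[1/p]}C$.
The $\cO(\chi)$-torsor attached to $c$ has as its local sections the functions $h$ on this space with
$\chi(w)w'(h)-h=c(w)$. Since $\varphi\beta=\beta$, the element $\beta$ is a meromorphic solution.
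It is defined on $\cY_{\mathbf F}\times_{W[1/p]}L$, and has poles only above the points $\infty_\tau$.

The fibre above $\infty_\tau$ is the orbit of the point
$b\otimes l\mapsto\tilde\tau\theta\varphi^{-j(\tau)}(b)\,l$, which $t$ maps to $\xi_\tau$.
The completed local ring of $\cY_{\mathbf F}\times_{W[1/p]}L$ below this point is identified with $B_{\dR}^+$ by
$b\otimes l\mapsto\varphi^{-j(\tau)}(b)\tilde\tau^{-1}(l)$.
There $\beta$ has the expansion $\iota_\tau(\beta)$, and $\ell_{\tau'}$ has the expansion $t_{\tau,\tau'}$.
So $\beta$ is regular at this point if $\tau\neq\sigma$, and by \eqref{eq:e}, $\beta-\ell^n$ is regular if $\tau=\sigma$.
By equivariance, $\beta$ is a section of the torsor away from $\infty_\sigma$, and
$\beta-\epsilon_{\xi_\sigma}\ell^n$ is a section near $\infty_\sigma$. Their difference is the asserted \v Cech cocycle.
\end{proof}

We return to $K$, and apply the above to each $K_v$ with $v\mid p$.
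The \emph{signature} of a CM type $\Sigma$ is the family $(d_v)$, where $d_v$ is the number of $\sigma\in\Sigma$ inducing $v$.
Fix a signature. Taking products over $C$, put
$$Y=\prod_v\B^*_{K_v,d_v},\qquad Q=Y/K_p^\times=\prod_v\Div^{d_v}_{K_v},\qquad P=\prod_v(\Div^1_{K_v})^{d_v}.$$
Let $m:P\to Q$ be multiplication, and put $\fS=\prod\fS_{d_v}$. We number the $d$ factors of $P$, and write $v(i)$ for
the place of the $i$-th factor. For a character $\eta$ of $\cG$, the sheaf $m^*\cO(\eta)$ is the external tensor product over $R$
of the sheaves $\cO(\eta_{v(i)})$, and this identification respects the action of $\fS$.

\begin{lemma}\label{lem:tr}
There is a map $\tr:H^d(P,m^*\cO(\eta))\to H^d(Q,\cO(\eta))$, natural in $(R,\eta)$, such that
$\tr\circ w^*=\tr$ for $w\in\fS$ and $\tr\circ m^*=|\fS|$. It is induced by a map of almost $\cO_C$-modules for $\cO^+(\eta)$.
\end{lemma}
\begin{proof}
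Let $S\to Q$ be strictly totally disconnected. Then $\cO^+(\eta)$ is free on $S$.
By Theorem \ref{thm:div}, $S\times_QP$ is quasi-compact, separated and pro-\'etale over $S$, hence affinoid perfectoid.
So $R^im_*m^*\cO^+(\eta)$ is almost zero for $i>0$ \cite[\S\S7--8]{Sc}.
Since $Q=P/\fS$ as sheaves, $\cO^+(\eta)$ is the sheaf of $\fS$-invariants of $m_*m^*\cO^+(\eta)$.
Let $\tr$ be induced by $\sum_{w\in\fS}w^*$.
\end{proof}

For $c_i\in H^1(K_{v(i)},\eta)$, we use \eqref{eq:gal} to define
$$\langle c_1,\dots,c_d\rangle=\tr(c_1\boxtimes\cdots\boxtimes c_d)\in H^d(Q,\cO(\eta)).$$
Let $\chi$ be critical of type $\Sigma=\{\sigma_1,\dots,\sigma_d\}$, where $\sigma_i$ induces $v(i)$.
Then \eqref{eq:eps} holds for the restriction $\chi_p$ of $\chi$ to $K_p^\times$.
Put $\xi=\prod_i\xi_{\sigma_i}\in Y(C)$. The common zero locus of the $\ell_{\sigma_i}$ on $Y$ is $K_p^\times\xi$,
and its image in $Q$ is one point. Let
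$$c_\chi=[\epsilon_\xi\ell^n]\in H^d(Q,\cO(\chi))$$
be the class supported there, with denominators $\ell_{\sigma_i}^{-n_{\sigma_i}}$.

\begin{proposition}\label{prop:prod}
We have $\langle\exp e_{\chi,\sigma_1},\dots,\exp e_{\chi,\sigma_d}\rangle=\pm c_\chi$, with a sign independent of $\chi$.
\end{proposition}
\begin{proof}
The class $m^*c_\chi$ is supported on the $\fS$-orbit of $z=(\infty_{\sigma_1},\dots,\infty_{\sigma_d})$, and this orbit is free.
We have $m^*\ell_\tau=\prod_j\ell_\tau(x_j)$, where $j$ runs over the factors at the place of $\tau$.
Near $z$, the function $\ell_\tau(x_j)$ is invertible unless $\tau=\sigma_j$, and
$m^*\epsilon_\xi=\prod_j\epsilon_{\xi_{\sigma_j}}(x_j)$.
Hence the component of $m^*c_\chi$ supported at $z$ is the external product $c$ of the classes
$[\epsilon_{\xi_{\sigma_j}}\ell^n]$. Since $m^*c_\chi$ is invariant, it equals $\sum_w w^*c$.
Applying $\tr$ gives $|\fS|c_\chi=|\fS|\tr(c)$ in a $C$-vector space. Now use Proposition \ref{prop:exp}.
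\end{proof}

\section{Eisenstein-Kronecker sums}\label{sec:EK}

Let $\Gamma\cong\Z^{d-1}$ be the group of units of $K$ congruent to $1$ modulo $\ff$. We fix an orientation of $\Gamma$.

We begin with a formal construction. Let $X$ be a space with an action of $\Gamma$, and let $\cF$ be an equivariant complex of sheaves
of vector spaces over a field $F$, with $R\Gamma(X,\cF)=F$. Let $D\subset X$ be a finite stable set,
with an equivariant evaluation map $\cF\to\bigoplus_{x\in D}F_x$ which is the diagonal on global sections.
Let $\cJ$ be the fibre of this map. An invariant function $\psi:D\to\Z$ with sum zero defines an equivariant morphism
\begin{equation}\label{eq:green}
R\Gamma(X,\cJ)=(F^D/F)[-1]\xrightarrow{\ \psi\ }F[-1],
\end{equation}
and hence a functional on equivariant cohomology
$$\Tr:H^d_\Gamma(X,\cJ)\to H^{d-1}(\Gamma,F)=F.$$
It applies to classes with coefficients in $\cF$ supported away from $D$. It commutes with pullbacks which are
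bijective on $D$ and respect evaluation. For us $D$ is always a group of $\fc$-torsion points, of order $N\fc$, and
$\psi=N\fc\cdot1_{\{0\}}-1_D$.

Fix a CM type $\Sigma$. For a fractional ideal $\fL$, let $A=A_\fL$ be the abelian variety over $\overline\Q$ with
$A(\C)=\C^\Sigma/\fL$. Let $A^\natural$ be its universal vector extension, and let $\cF$ be the direct image of
$\cO_{A^\natural}$ on $A$. This is a union of vector bundles, and $R\Gamma(A,\cF)=\overline\Q$ by \cite[Th\'eor\`eme 2.4.1]{La}.
Every torsion point of $A$ has a unique torsion lift to $A^\natural$. We take $D=A[\fc]$ and evaluate at these lifts.

Choose a basis $(\omega_\tau)_{\tau\in I}$ of $H^1_{\dR}(A_{\cO_K}/\overline\Q)$ on which $K$ acts through the embeddings $\tau$,
and let $\Omega_\tau$ be the integral of $\omega_\tau$ over the cycle $1\in\cO_K$.
By isogeny, the $\omega_\tau$ are invariant differentials on every $A^\natural_\fL$.
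For $\mu\in K/\fL$, let $y_{\mu,\tau}$ be the formal primitive of $\omega_\tau$ vanishing at the torsion lift of $\mu$.
The $y_{\mu,\sigma}$ with $\sigma\in\Sigma$ are formal coordinates on $A$ at $\mu$, and the others are formal sections of $\cF$.

Let $n\in\Z^I$ be negative exactly on $\Sigma$. Let $\phi:K/\fL\to\overline\Q$ have finite support disjoint from $D$,
and suppose that $\phi(\gamma\mu)\gamma^n=\phi(\mu)$ for $\gamma\in\Gamma$. Consider the local cohomology class
$$c_\phi=\sum_\mu\phi(\mu)\,[\,y_\mu^{\,n}\,].$$
It depends only on finite jets of the $y_{\mu,\tau}$, so it is algebraic, and it is $\Gamma$-invariant.
Local cohomology of a vector bundle at a point of a smooth $d$-dimensional space vanishes in degrees below $d$.
This holds in the algebraic, complex analytic and rigid analytic settings. In each of them, therefore,
\begin{equation}\label{eq:uniq}
\text{$c_\phi$ lifts uniquely to equivariant cohomology with supports.}
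\end{equation}
Put $\phi_\psi(\lambda)=\sum_{x\in D}\psi(x)\phi(\lambda+x)$.

\begin{proposition}\label{prop:EK}
With a sign depending only on orientations, we have
$$\Tr(c_\phi)=\pm(-\Omega)^n\sum_{\lambda\in K^\times/\Gamma}\phi_\psi(\lambda)\,\lambda^n\,|N\lambda|^{-s}\Big|_{s=0},$$
where the sum is defined by analytic continuation. In particular, the right hand side is algebraic.
\end{proposition}
\begin{proof}
By GAGA we may compute over $\C$. We have $A^\natural(\C)=(\C^d\times\C^d)/\fL$ with coordinates $(z,w)$, and the torsion lift of
$\mu$ is $(\mu,\bar\mu)$, where $\mu_j=\sigma_j(\mu)$. Put $a_j=-n_{\sigma_j}\ge1$ and $b_j=n_{\bar\sigma_j}\ge0$. Then
$y_\mu^n=\Omega^n(z-\mu)^{-a}(w-\bar\mu)^b$. We drop the factor $\Omega^n$ during the computation.

Let $\Gamma$ act on $\R_{>0}^d$ by $t_j\mapsto|\sigma_j(\gamma)|^{-2}t_j$. It preserves $r=(t_1\cdots t_d)^{1/d}$,
and acts freely and cocompactly on the contractible manifold $M=\{r=1\}$.
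Consider the invariant $\cF$-valued currents on $A\times M$ which are antiholomorphic in type along $A$ and smooth near $D\times M$,
with differential $\mathbf d=\bar\partial+d_M$. They compute $H^*_\Gamma(A,\cF)$, and the fibre of their evaluation on $D\times M$
computes $H^*_\Gamma(A,\cJ)$. By \eqref{eq:uniq}, $c_\phi$ is represented up to sign by
$$\delta=\sum_\mu\phi(\mu)(w-\bar\mu)^b\bigwedge_j\bar\partial\,(z_j-\mu_j)^{-a_j}.$$
Hence, if $\delta=\mathbf dG$ in this complex, then $\Tr(c_\phi)=\pm\int_{(D\times M)/\Gamma}\psi\,G$.

To find $G$, put $u=z-\mu$ and consider the smooth invariant form on $A\times\R_{>0}^d$
$$\vartheta=\sum_{\mu\in K}\phi(\mu)(w-\bar\mu)^b\bigwedge_j
\frac{(t_j\bar u_j)^{a_j-1}}{(a_j-1)!}\,e^{-t_j|u_j|^2}\,(t_j\,d\bar z_j+\bar u_j\,dt_j).$$
The $j$-th factor is $u_j^{-a_j}(\bar\partial+d_t)\,g_{a_j}(t_j|u_j|^2)$, where
$g_a(x)=\int_0^x y^{a-1}e^{-y}dy/(a-1)!$. So $\vartheta$ is closed for $\bar\partial+d_t$.
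Writing $\vartheta=\vartheta_r+dr\wedge\Psi_r$, we get $\partial_r\vartheta_r=\mathbf d\Psi_r$.

Let $r\to\infty$. Pair the $j$-th factor with a test function and expand the latter at $u_j=0$.
The coefficient of $d\bar z_j$ tends to that of $\bar\partial u_j^{-a_j}$, and the coefficient of $dt_j/t_j$ is $O(t_j^{-1})$.
Thus $\vartheta_r\to\delta$ and $\Psi_r=O(r^{-2})$ as currents. Away from the support of $\phi$, both decay exponentially
with all derivatives.

Let $r\to0$. Put $\nu=w-\bar z$ and apply Poisson summation in $z$, with $\nu$ fixed.
The nonconstant Fourier modes decay exponentially in $1/r$. For the constant mode we integrate over $u\in\C^d$, using
$w-\bar\mu=\nu+\bar u$. Every positive power of $\bar u_j$ integrates to zero.
So the constant mode is $c\,\nu^b\,d\bar z_1\wedge\cdots\wedge d\bar z_d$ for a constant $c$, which is zero unless all $a_j=1$.
It contributes nothing to $\Psi_r$. Since $\bar\partial\nu_j=-d\bar z_j$, it equals $\mathbf dH$ for the invariant form
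$$H=-c\,(b_1+1)^{-1}\nu_1\nu^b\,d\bar z_2\wedge\cdots\wedge d\bar z_d,$$
and $H$ vanishes at torsion lifts.

We may therefore take $G=H+\int_0^\infty\Psi_r\,dr$, and obtain
$\Tr(c_\phi)=\pm\int_{(D\times\R^d_{>0})/\Gamma}\psi\,\vartheta$.
Insert the factor $(t_1\cdots t_d)^s$. The integral is entire in $s$, by the decay at both ends.
For $\mathrm{Re}(s)\gg0$ it unfolds, with $u=x-\mu$ and $x\in D$, to
$$\prod_j\frac{\Gamma(a_j+s)}{\Gamma(a_j)}\sum_{u\in K^\times/\Gamma}\phi_\psi(-u)\,\bar u^{\,b}u^{-a}\,|Nu|^{-s}.$$
Put $\lambda=-u$ and $s=0$.
\end{proof}

\section{The integral $p$-adic $L$-function}

Fix a signature $(d_v)$ of a CM type. Let $\A^p$ be the ring of finite adeles of $K$ away from $p$, and $\hat\cO^p$ its ring of integers.
All the abelian varieties of \S\ref{sec:EK} have good reduction. Let $\bar A$ be the reduction over $k$ of $\C^{\Sigma_0}/\cO_K$,
for one CM type $\Sigma_0$ of this signature. Its rational Tate module away from $p$ is $\A^p$.

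\begin{lemma}\label{lem:isog}
For every $\Sigma$ of signature $(d_v)$, there is a $K$-linear isogeny from $\bar A$ to the reduction of $\C^\Sigma/\cO_K$.
\end{lemma}
\begin{proof}
Over a large finite field, the two Frobenius endomorphisms are elements of $K$. They have the same archimedean absolute values,
are units away from $p$, and have the same valuations above $p$ by the Shimura-Taniyama formula.
So they agree after a further extension. Tate's theorem \cite{Ta} gives a nonzero $K$-linear homomorphism.
It is an isogeny because $[K:\Q]=2d$.
\end{proof}

For $\alpha\in(\A^p)^\times$, let $\bar A_\alpha$ be the abelian variety, prime-to-$p$ isogenous to $\bar A$,
whose Tate module away from $p$ is $\alpha\ff\hat\cO^p$. On $p$-adically complete $W$-algebras consider the functors
$$R\mapsto\varprojlim_{p}\bar A_\alpha(R/p),\qquad R\mapsto\varprojlim_p\bar A[p^\infty](R/p).$$
Let $\cX_\alpha$ and $\tilde G$ be their generic fibres over $C$.
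The isocrystal of $\bar A[v^\infty]$ has rank one over $\breve K_v$ and dimension $d_v$.
By \cite[Theorem A]{SW1} and \cite[\S15.2]{SW2}, the universal cover of a $p$-divisible group over $k$ is the sheaf of sections
of the corresponding vector bundle on the curve. So we may fix a $K_p$-linear isomorphism, defined over $k$,
$$\kappa:\prod_v\B_{K_v,d_v}\xrightarrow{\ \sim\ }\tilde G.$$

\begin{proposition}\label{prop:X}
Let $A$ be as in \S\ref{sec:EK}, with a $K$-linear quasi-isogeny from $\bar A_\alpha$ to its reduction
which is an isomorphism on Tate modules away from $p$.

i) We have $\cX_\alpha=\varprojlim_pA$. This is a quasi-compact perfectoid space, and
$\cO_C\to R\Gamma(\cX_\alpha,\cO^+)$ is an almost isomorphism.

ii) The map $\tilde G\to\cX_\alpha$ is an open immersion, and $[\tilde G]$ is open in $[\cX_\alpha]$.

iii) The projection $\pr:\cX_\alpha\to A$ lifts to a $K$-equivariant homomorphism $\pr^\natural$ to $A^\natural$.
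On $\tilde G$, the $\omega_\tau$-coordinate of $\log\circ\,\pr^\natural\circ\kappa$ is a nonzero constant multiple of $\ell_\tau$.
\end{proposition}
Here equivariance means equivariance for the action of $\cO_K$.
\begin{proof}
i) The functor $\varprojlim_pA$ is unchanged by $p$-power isogenies and by nilpotent thickenings.
This gives the first assertion. The formal scheme $\varprojlim_pA$ is covered by integral perfectoid affines
\cite[Lemme A.16]{PS}. On their generic fibres, $R\Gamma(\cO^+)$ is almost the coordinate ring.
Multiplication by $p$ acts on $H^i(A,\cO/p)$ by $p^i$, so the higher cohomology vanishes in the limit.

ii) The image of $\tilde G$ is the inverse image under $\pr$ of the open residue discs of the points of $A[p^\infty](k)$.

iii) Put $\pr^\natural((x_i)_i)=\lim p^i\hat x_i$, where $\hat x_i$ is any local integral lift of $x_i$ to $A^\natural$.
The map $\log\circ\,\pr^\natural$ is the quasi-logarithm of \cite[\S3.2]{SW1}. By \cite[\S3.5]{SW1}, it is the map $\theta$ on the
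Frobenius eigenspace in the tensor product of the Dieudonn\'e module with $B^+_{\mathrm{cris}}$.
Decompose this module under $K_p$. Its component above $v$ on which the unramified subfield acts by $\varphi^j$
is obtained from the component $j=0$ by applying $\varphi^j$.
So the $\tau$-coordinate is $\theta\varphi^{j(\tau)}\otimes\tau$, up to a change of basis in a line.
\end{proof}

Let $\Delta$ be the group of units of $\cO_K[1/p]$ congruent to $1$ modulo $\ff$. It is free abelian, and we write
$\Delta=\Gamma\times\Pi$. The valuations embed $\Pi$ in $\prod_{v\mid p}\Z$ with finite index.
By Lemma \ref{lem:rho}, $\Pi$ acts freely, properly discontinuously and cocompactly on $[Y]$.

The group $\Delta$ acts on $\cX_\alpha$, whose torsion subgroup is $\A^p/\alpha\ff\hat\cO^p$.
It fixes the class $x_\alpha$ of $\alpha$, and preserves the subgroup $D$ of $\fc$-torsion points and the function $\psi$.
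We obtain a $\Delta$-equivariant open immersion
$$i_\alpha:Y\to\cX_\alpha\setminus D,\qquad y\mapsto x_\alpha+\kappa(y).$$
It misses $D$ because $\ff\neq\cO_K$ is prime to $p\fc$.

Let $\cM$ be the derived direct image of $\cO$ from the v-site of $\cX_\alpha$ to the compact space $[\cX_\alpha]$.
By Proposition \ref{prop:X}, extension by zero followed by \eqref{eq:green} is a $\Delta$-equivariant morphism
\begin{equation}\label{eq:c}
R\Gamma_c([Y],\cM)\to C[-1].
\end{equation}
The complex $\cM|_{[Y]}$ descends to the compact space $[Y]/\Pi$.
The direct image with proper supports of $\Z$ along this covering is a local system of free $\Z[\Pi]$-modules of rank one.
The Koszul resolution of $\Z$ over $\Z[\Pi]$ therefore gives a $\Gamma$-equivariant isomorphism
$$R\Gamma([Y]/\Pi,\cM)=\Z\otimes^{L}_{\Z[\Pi]}R\Gamma_c([Y],\cM).$$
Since $\Pi$ acts trivially on $C$, \eqref{eq:c} induces $R\Gamma([Y]/\Pi,\cM)\to C[-1]$. Applying $H^d(\Gamma,-)$, we get
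$$\Tr_\alpha:H^d_\Delta(Y,\cO)\to H^{d-1}(\Gamma,C)=C.$$

Suppose that a class is supported on $\bigsqcup_{\gamma\in\Pi}\gamma Z_0$, with $Z_0$ compact and $\Gamma$-stable.
By excision it comes from a class $c_0$ in $\Gamma$-equivariant cohomology with supports in $Z_0$, through the natural map
$R\Gamma_c([Y],\cM)\to R\Gamma([Y]/\Pi,\cM)$. Hence
\begin{equation}\label{eq:supp}
\text{the value of $\Tr_\alpha$ on this class is $\Tr(c_0)$, computed on $\cX_\alpha$.}
\end{equation}

The image of $\Delta\subset K_p^\times$ in $\cG$ is trivial. So for any $(R,\eta)$, pullback gives a map
$H^d(Q,\cO(\eta))\to H^d_\Delta(Y,\cO)\otimes R$. Let $\alpha$ run over representatives of the finite group
$(\A^p)^\times/K^\times U(\ff)$, where $U(\ff)$ is the group of units of $\hat\cO^p$ congruent to $1$ modulo $\ff$.
For $c_i\in H^1(K_{v(i)},\eta)$ we define
\begin{equation}\label{eq:def}
\cL_\eta(c_1,\dots,c_d)=\sum_\alpha\eta(\alpha)^{-1}\Tr_\alpha\langle c_1,\dots,c_d\rangle\in C\otimes R.
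\end{equation}
This is $R$-multilinear. By Lemma \ref{lem:tr} it changes sign when two classes at the same place are exchanged,
so it is alternating in those classes. Now
$$\textstyle\bigwedge^dH^1(K_p,\eta)=\bigoplus_{(d_v)}\bigotimes_v\bigwedge^{d_v}H^1(K_v,\eta).$$
We define $\cL_\eta$ by \eqref{eq:def} on each summand indexed by the signature of a CM type, and by zero on the others.
It is natural in $(R,\eta)$.

\begin{proposition}\label{prop:int}
i) The values of $\cL_\eta$ lie in $W\otimes R$.

ii) Let $H$ be a quotient of $\cG$, let $R_0$ be finite flat over $\Z_p$, and let $\eta:\cG\to R_0[[H]]^\times$ be continuous.
Then the forms for the finite flat quotients of $R_0[[H]]$ combine to a form $\cL_\eta$ with values in $(W\otimes R_0)[[H]]$.
\end{proposition}
\begin{proof}
i) The classes $c_i$ have coefficients in $\cO^+(\eta)$ by \eqref{eq:gal}. By Lemma \ref{lem:tr} and Proposition \ref{prop:X} i),
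every later step is also defined for $\cO^+$ in the category of almost $\cO_C$-modules, compatibly with inverting $p$.
So the product of the value with any element of the maximal ideal of $\cO_C$ lies in $\cO_C\otimes R$. Hence so does the value.

The spaces $P$, $Q$, $Y$, $\cX_\alpha$, the maps between them, the points of $D$ and the classes $c_i$ are all obtained by base change
from $W$. So the value is fixed by the continuous automorphisms of $C$ over $W$. By the Ax-Sen-Tate theorem it lies in $W\otimes R$.

ii) The finite flat quotients $R'$ form a directed system. The union of their $\Z_p$-duals is a saturated submodule of the
continuous dual of $R_0[[H]]$, and it is dense because it contains the locally constant functions.
Taking $\mathrm{Hom}(-,W)$ gives $\varprojlim W\otimes R'=(W\otimes R_0)[[H]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part i) is Proposition \ref{prop:int}. For ii), fix $\Sigma$ and an isogeny as in Lemma \ref{lem:isog}.
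The rational Tate modules of $\C^\Sigma/\cO_K$ are $\A^p$ and $K_p$. The isogeny acts on $\A^p$ by an idele $g^p$.
The kernel of the logarithm on $\tilde G$ is the rational $p$-adic Tate module. By Proposition \ref{prop:X} iii) it is also $\kappa(K_p\xi)$.
So $\kappa(\xi)$ is an element $g_p\in K_p^\times$. Let $g_\Sigma$ be the image of the idele $g^pg_p$ in $\cG$.
Define $\Omega_{p,\tau}\in C^\times$ by
\begin{equation}\label{eq:per}
(\log\circ\,\pr^\natural\circ\kappa)_\tau=-\tau(g_p)\,\Omega_{p,\tau}\,\ell_\tau.
\end{equation}
These data do not depend on $\chi$ or $\alpha$.

Let $\chi$ be critical of type $\Sigma$. By Proposition \ref{prop:prod} we have to compute
$\sum_\alpha\chi(\alpha)^{-1}\Tr_\alpha(c_\chi)$. Choose a fundamental domain $U$ for $\Pi$ in $K_p^\times$
which is a finite union of cosets of $\cO_{K_p}^\times$. The pullback of $c_\chi$ to $Y$ is supported on the
$\Pi$-translates of $Z_0=g_p^{-1}U\xi$. Let $c_0$ be its part supported on $Z_0$.

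Fix $\alpha$. Let $\fL$ be a fractional ideal whose completion away from $p$ is $g^p\alpha\ff\hat\cO^p$.
We take $\fL_p$ so small that $U$ is a union of cosets of $\fL_p$ on each of which $\epsilon$ is constant.
Then Proposition \ref{prop:X} applies to $A=A_\fL$. Write $\mu\in K/\fL$ as $(\mu^p,\mu_p)$, and put
$$\phi(\mu)=\begin{cases}\epsilon(\mu_p)&\text{if $\mu^p$ is the class of $g^p\alpha$ and $\mu_p\in U$,}\\0&\text{otherwise.}\end{cases}$$
For $\lambda\in K^\times$, reciprocity gives
\begin{equation}\label{eq:rec}
\epsilon(\lambda)\lambda^n=\chi_p(\lambda)^{-1}=\chi(\lambda^p),
\end{equation}
where $\lambda^p$ is the image of $\lambda$ in $(\A^p)^\times$. This shows that $\epsilon$ has algebraic values, and that
$\phi$ satisfies the hypotheses of Proposition \ref{prop:EK}. The inverse image of the support of $\phi$ under $\pr$ is $i_\alpha(Z_0)$.

We compare $c_0$ with $c_\phi$. The series $y_{\mu,\tau}$ converge above small $\Gamma$-stable $p$-adic polydiscs around
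the support of $\phi$, and they are eigenfunctions for $\Gamma$. The fractions $[y_\mu^n]$ thus define an equivariant class on the rigid
analytic space of $A$. By \eqref{eq:uniq}, it is the class induced by $c_\phi$.
The logarithm kills torsion points, so near $Z_0$ the pullback of $y_{\mu,\tau}$ by $\pr^\natural\circ i_\alpha$ is \eqref{eq:per}.
At the point of $Z_0$ with $p$-component $\mu_p$, the function $\epsilon_\xi$ equals $\epsilon(g_p)^{-1}\epsilon(\mu_p)$.
Since $\epsilon(g_p)^{-1}g_p^{-n}=\chi_p(g_p)$, we obtain the equality of equivariant classes with supports
$$c_0=\chi_p(g_p)\,(-\Omega_p)^{-n}\,\pr^*c_\phi.$$
Here $\pr^*$ uses the map $\pr^{-1}\cF\to\cO$ given by $\pr^\natural$. As $\pr^\natural$ is a homomorphism, it sends
$D$ bijectively onto the torsion lifts of $A[\fc]$. So $\Tr(\pr^*c_\phi)=\Tr(c_\phi)$.
By \eqref{eq:supp}, \eqref{eq:rec} and Proposition \ref{prop:EK},
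$$\Tr_\alpha(c_\chi)=\pm\frac{\chi_p(g_p)}{\Omega_p^n}\,\Omega^n\bigl(N\fc\cdot S_\alpha(\cO_K)-S_\alpha(\fc)\bigr),\qquad
S_\alpha(\mathfrak a)=\sum_\lambda\chi(\lambda^p)|N\lambda|^{-s}\Big|_{s=0}.$$
The last sum is over $\lambda\in K^\times/\Gamma$ with $\lambda\in U$ and $\lambda^p\in g^p\alpha(1+\ff\mathfrak a^{-1}\hat\cO^p)$.

Let $\mathfrak b$ be the ideal of the idele $\lambda^p/g^p\alpha$. Then $\chi(\lambda^p)=\chi(g^p\alpha)\chi(\mathfrak b)$.
As $\alpha$ and $\lambda$ vary, $\mathfrak b$ runs exactly once through the ideals prime to $p\ff$ for which $\mathfrak{ab}$ is integral.
Split the sum according to $\alpha$ and to the valuations of $\lambda$ above $p$. There are finitely many pieces,
and on each of them $|N\lambda|/N\mathfrak b$ is constant.
Each piece is a partial Hecke $L$-series with $n_\sigma\neq n_{\bar\sigma}$, hence is entire.
So we may replace $|N\lambda|$ by $N\mathfrak b$ at $s=0$, and
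$$\sum_\alpha\chi(\alpha)^{-1}S_\alpha(\mathfrak a)=\chi(g^p)\,\chi(\mathfrak a)^{-1}L_{p\ff}(\chi,0).$$
This proves ii).
\end{proof}

\section{Relations to Katz's, Rubin's and Perrin-Riou's results}

We first prove the congruences. They play for all $K$ the role which the congruences of Katz and Chellali play
for Bernoulli-Hurwitz numbers.

\begin{proof}[Proof of Corollary \ref{cor:cong}]
By Theorem \ref{thm:main}, $\det(\lambda_{i\sigma})L^*(\chi)=\cL_\chi(c_1\wedge\cdots\wedge c_d)$, which is integral.
For the congruence, put $R=O\times_{O/\mathfrak n}O$ and $\eta=(\chi,\chi')$.
The exact sequence $0\to R\to O\oplus O\to O/\mathfrak n\to0$ shows that $(c_i,c_i')$ lifts to $H^1(K_p,\eta)$.
The value of $\cL_\eta$ on these lifts lies in $W\otimes R$, and its two projections give the two sides.
\end{proof}

Next let $K$ be a CM field with maximal totally real subfield $F$. Suppose that $p$ is odd and splits completely in $F$.
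The primes $u\mid p$ of $F$ may be split, inert or ramified in $K$.
Let $\chi_0$ be an algebraic Hecke character of conductor dividing $\ff p^\infty$ such that $\mathrm{Ind}_K^F\chi_0$ has cyclotomic
determinant. Assume that the reduction of $\mathrm{Ind}_K^F\chi_0$ has no $G_{F_u}$-invariants for any $u\mid p$.
Let $H$ be the Galois group of the anticyclotomic $\Z_p^d$-extension, and let $\eta$ be the product of $\chi_0$ with the tautological
character to $O[[H]]^\times$. Each $T_u=(\mathrm{Ind}_K^F\eta)|_{G_{F_u}}$ is a symplectic self-dual representation of $G_{\Q_p}$ of rank two.

Burungale, Kobayashi, Nakamura and Ota \cite[Theorem 1.3]{BKNO} prove, generalizing Rubin's conjecture \cite{Ru}, \cite{BKO}, that
$$H^1(\Q_p,T_u)=H^1_+\oplus H^1_-$$
with summands free of rank one and compatible with base change. At a de Rham specialization $\chi$, the Bloch-Kato subgroup $H^1_f$ is
the summand of sign $-\hat\varepsilon_u(\chi)$, where $\hat\varepsilon_u(\chi)=\pm1$ is their completed epsilon constant.
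Choose a generator $c_u^{\pm}$ of $H^1_\mp$.

\begin{theorem}\label{thm:signed}
For each family of signs $\varepsilon=(\varepsilon_u)_{u\mid p}$ there is a measure $L^\varepsilon\in(W\otimes O)[[H]]$ with the following property.
Let $\nu$ be a character of $H$ such that $\chi=\chi_0\nu$ is an algebraic Hecke character and
$\hat\varepsilon_u(\chi)=\varepsilon_u$ for all $u$. Then $\chi$ is critical, say of type $\{\sigma_u\}_u$, and
$$\nu(L^\varepsilon)=\pm\prod_u\lambda_u(\chi)\cdot L^*(\chi).$$
Here $\lambda_u(\chi)$ is the nonzero local constant defined by $c_u^{\varepsilon_u}(\nu)=\exp(\lambda_u(\chi)e_{\chi,\sigma_u})$,
and the sign depends only on the CM type.
\end{theorem}
\begin{proof}
By Shapiro's lemma, $H^1(K_p,\eta)=\bigoplus_uH^1(\Q_p,T_u)$. Put $L^\varepsilon=\cL_\eta(\bigwedge_uc_u^{\varepsilon_u})$, using
Proposition \ref{prop:int} ii). Self-duality gives $n_\sigma+n_{\bar\sigma}=-1$, so $\chi$ is critical.
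As $\chi$ has weight $-1$, crystalline Frobenius does not have the eigenvalue $1$, and $\exp$ is an isomorphism onto $H^1_f$.
The class $c_u^{\varepsilon_u}(\nu)$ generates this line. The formula now follows from Theorem \ref{thm:main}.
\end{proof}

Thus every central value in the anticyclotomic family, of any weight, is interpolated by one of $2^d$ measures.
For $d=1$, functions of this kind were obtained from elliptic units in \cite{Ru}, \cite{BKO} and \cite{BKNO}.

Finally let $K$ be arbitrary again, and let $p$ be odd and unramified in $K$.
Let $\chi$ have conductor dividing $\ff$, with $n=-1$ on $\Sigma$ and $n=0$ elsewhere.
Such characters occur in the Tate modules of CM abelian varieties over $K$.
Put $\mathbf D=\bigoplus_{v\mid p}D_{\mathrm{cris}}(K_v,\chi)$. For $\delta=\delta_1\wedge\cdots\wedge\delta_d\in\bigwedge^d\mathbf D$,
let $\det_\Sigma(\delta)$ be the determinant of the coordinates of the $\delta_i$ on the vectors $e_{\chi,\sigma}$, $\sigma\in\Sigma$.
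Fix a compatible system $(\zeta_{p^m})$ of roots of unity, and identify $\mathrm{Gal}(K(\mu_{p^\infty})/K)$ with $\Z_p^\times$.
The next theorem gives an interpolation formula of the shape conjectured by Perrin-Riou \cite{PR2} (see \cite[Conjecture 3.6]{BL}).
When $K$ is itself a CM field, such distributions can often be obtained from Hilbert modular forms.

\begin{theorem}\label{thm:cyc}
There is a linear map $\delta\mapsto L_\delta$ from $\bigwedge^d\mathbf D$ to tempered distributions on $\Z_p^\times$ such that,
for every Dirichlet character $\nu$ of conductor $p^m>1$,
$$\nu(L_\delta)=\Bigl(p^{-m}\sum_{a\bmod p^m}\nu(a)\zeta_{p^m}^a\Bigr)^{d}\,{\det}_\Sigma(\varphi^{-m}\delta)\,L^*(\chi\nu).$$
\end{theorem}
\begin{proof}
We have $\mathrm{Fil}^{-1}\mathbf D=\mathbf D$, and the eigenvalues of $\varphi$ have complex absolute value $p^{-1/2}$.
Perrin-Riou's exponential map (\cite{PR1}, \cite[\S II.5]{Be}), applied with $h=1$ to $(1+T)\otimes\delta_i$, therefore gives
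a class $c_i$ in cyclotomic Iwasawa cohomology with tempered coefficients. Its specialization at $\nu$ is
$$\exp\Bigl(p^{-m}\sum_a\bigl(\zeta_{p^m}^a\otimes\nu(a)\bigr)\,\varphi^{-m}\delta_i\Bigr).$$
By \eqref{eq:e}, multiplication by $\sum_a\zeta_{p^m}^a\otimes\nu(a)$ sends $e_{\chi,\sigma}$ to
$\sum_a\nu(a)\tilde\sigma(\zeta_{p^m})^a\,e_{\chi\nu,\sigma}$.
The product over $\sigma\in\Sigma$ of these Gauss sums is $\nu(a_0)(\sum_a\nu(a)\zeta_{p^m}^a)^d$,
for an element $a_0\in\Z_p^\times$ independent of $\nu$.
Let $\eta$ be the product of $\chi$ with the tautological character of $\Z_p^\times$, and put
$L_\delta=[a_0]^{-1}\cL_\eta(c_1\wedge\cdots\wedge c_d)$. The formula follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
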